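\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}

\newcommand{\MM}{\mathrm{MM}}
\newcommand{\VC}{\mathrm{VC}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\ee}{\mathrm{e}}

\title{Estimating Maximum Matching Size from a Vanishing Fraction of the Edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a graph with $n$ vertices and $m$ edges can be accessed only by drawing uniformly random edges. Does one have to draw a constant fraction of the edges to learn the size of a maximum matching? Kapralov, Mitrovi\'c, Norouzi-Fard and Tardos (SODA 2020) obtained a constant factor approximation from $m$ samples, and proved that $m^{1-o(1)}$ samples are necessary.

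We show that $o(m)$ samples suffice even for a $(1\pm\eps)$-approximation. This holds for every fixed $\eps>0$ and all graphs whose matching number tends to infinity, with no assumption on degrees or bipartiteness. For every constant approximation factor above $2$ we determine the sample complexity up to a constant: it is $\Theta(m/\log N)$ on graphs with a matching of size $N$ and $m\ge N\log^3N$ edges. In particular it is $\Theta(m/\log n)$ for polynomially dense graphs.

Our estimators treat the matching number as the number of roots of the matching polynomial, and recover it from power sums of these roots. The $(1\pm\eps)$-approximation combines this with graph containers for the Tutte--Berge formula.
\end{abstract}

\section{Introduction}

Drawing uniformly random edges is one of the weakest ways to access a graph. The algorithm cannot choose where to look, and it cannot ask for the degree or the neighbors of a vertex. Kapralov, Mitrovi\'c, Norouzi-Fard and Tardos~\cite{KMNT20} asked how many such samples are needed to estimate the size of a maximum matching. They gave a constant factor approximation from $m$ samples, in $O(\log^2n)$ bits of memory, and a lower bound of $m^{1-o(1)}$ samples. These bounds leave the following open.

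\begin{center}
\fbox{\parbox{0.9\textwidth}{\centering
Can the size of a maximum matching be estimated from $o(m)$ iid edge samples?\\
If so, how many samples are needed, and how accurate can the estimate be?}}
\end{center}

The matching number of the sample itself is not a good estimate. A sample of $pm$ edges from a disjoint union of large stars hits every star, while a sample from a perfect matching contains only about a $p$ fraction of it. An estimator therefore has to account for parts of the graph in which it has seen no edge at all.

We write $\MM(G)$ and $\VC(G)$ for the sizes of a maximum matching and a minimum vertex cover. A $C$-approximation is a number $\hat\mu$ with $\hat\mu\le\MM(G)\le C\hat\mu$. Our first result settles the sample complexity for every constant factor above $2$.

\begin{theorem}\label{thm:tight}
\begin{enumerate}
\item[(a)] For every $\eps\in(0,1]$ and all sufficiently large $N$, there is an algorithm (Algorithm~\ref{alg:main}) that draws
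\[
O\!\left(\frac{\log^2(2/\eps)}{\eps^2}\cdot\frac{m}{\log N}\right)
\]
iid edges from any graph $G$ with $m$ edges and $\MM(G)\ge N$, and with probability at least $0.95$ outputs $\hat\mu$ such that $\hat\mu\le\MM(G)\le\VC(G)\le(2+\eps)\hat\mu$.
\item[(b)] For every $C\ge1$ there is $c>0$ such that the following holds for all sufficiently large $N$ and all $m\ge N\log^3N$. No algorithm that draws at most $cm/\log N$ iid edges outputs a $C$-approximation with probability $2/3$ on all bipartite graphs with $m$ edges, at most $(N+m/N)/c$ vertices, and a matching of size $N$.
\end{enumerate}
\end{theorem}

Part (a) is proved in Section~\ref{sec:correct} and part (b) in Section~\ref{sec:lower}. Every graph has $\MM(G)\ge m/(2n)$, since the endpoints of a maximal matching cover all edges. Taking $N=m/(2n)$ in (a) and $N=\lceil\sqrt m\rceil$ in (b) gives the following.

\begin{corollary}
Fix $C>2$ and $\gamma>0$. There is $c'>0$ such that, for $n^{1+\gamma}\le m\le c'n^2$, the sample complexity of $C$-approximating maximum matching size in graphs with $n$ vertices and $m$ edges is $\Theta(m/\log n)$.
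\end{corollary}

Our second result is that a vanishing fraction of the edges determines the matching number almost exactly. Here $\log^{(h)}$ is the $h$-fold iterated logarithm.

\begin{theorem}\label{thm:eps}
For every $\eps\in(0,1)$ there is $h=O(1/\eps^2)$ such that the following holds for all sufficiently large $N$. There is an algorithm that draws $O(m/\log^{(h)}N)$ iid edges from any graph $G$ with $m$ edges and $\MM(G)\ge N$, and with probability at least $0.9$ outputs $\hat\mu$ such that $|\hat\mu-\MM(G)|\le\eps\,\MM(G)$.
\end{theorem}

The proof is in Section~\ref{sec:eps}. Letting $\eps$ tend to zero slowly, we get a $(1\pm o(1))$-approximation from $o(m)$ samples whenever $N\to\infty$. This condition cannot be dropped. A star with $m$ edges looks the same as a graph in which $N$ of its edges are replaced by isolated edges, until one of those $N$ edges is drawn.

Both theorems concern the number of samples only. Unlike the algorithm of~\cite{KMNT20}, our estimators store their samples, and the one in Theorem~\ref{thm:eps} takes exponential time. For factors at most $2$ we do not know the exact sample complexity; it lies between the bounds of Theorem~\ref{thm:tight}(b) and Theorem~\ref{thm:eps}.

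\paragraph{Our techniques: counting roots of the matching polynomial.}
If $G$ is a union of stars, then $\MM(G)$ is the number of stars, and we face the problem of counting distinct elements from a sample. The optimal estimator of Wu and Yang~\cite{WY19} for that problem approximates the indicator of ``the star is nonempty'' by a polynomial in the size of the star. For a general graph we replace the star sizes by the numbers $x_i>0$ in the factorization $\prod_i(1+x_iz)$ of the matching polynomial. There are exactly $\MM(G)$ of these numbers. Their power sums count small trees in $G$, and so have unbiased estimators.

The obstacle is that the $x_i$ can be huge, and a sample at rate $q$ cannot be used to bound them by $O(1/q)$. We show that a greedy matching on one sample, followed by deleting the vertices touched by another, gives the $x_i$ an exponential tail at scale $1/q$. This is just enough to control an expansion in Laguerre polynomials of degree $O(1/q)$. The resulting estimator has variance $2^{O(1/q)}\MM(G)$, so we can afford $q\approx1/\log N$.

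\paragraph{Our techniques: from factor $2$ to $1+\eps$.}
The factor $2$ comes from committing to a greedy matching. In a graph of bounded average degree this step is unnecessary, and a truncated version of our estimator is accurate except with exponentially small probability. For a dense graph we use the Tutte--Berge formula to write $\MM(G)$, approximately, as a minimum over many sparse instances. The container method lists these instances using only a sample. A pigeonhole argument makes the list short enough, relative to the sparsity of its members, for a union bound.

\paragraph{Our techniques: the lower bound.}
We use the moment matching method from support size estimation. Two distributions with the same first $\Theta(\log N)$ moments decide how many edges in each group of $O(\log^2N)$ edges are useful for a matching. The remaining edges go into a dense graph with a small vertex cover. With $cm/\log N$ samples, no group is sampled often enough to reveal which distribution was used.

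\subsection{Related Work}

Kapralov, Khanna and Sudan~\cite{KKS14} gave a polylogarithmic approximation to matching size from a random order stream in polylogarithmic space. The constant factor algorithm of~\cite{KMNT20} for iid samples was recently carried over to random order streams by Farhadi, Hajiaghayi and Monemizadeh~\cite{FHM26a}. With near-linear space, Farhadi, Hajiaghayi and Mahdavi~\cite{FHM26b} find a $(1-\eps)$-approximate matching in one random order pass. They use a short prefix to decide which later edges to keep. All these algorithms read $\Omega(m)$ edges. To our knowledge, no algorithm with $o(m)$ samples was known for general graphs, for any constant factor. For graphs of bounded degree, matching size is determined up to $\eps n$ by local statistics~\cite{NO08,MMPS17}; the difficulty in our setting is that degrees are arbitrary.

Theorem~\ref{thm:tight} parallels the history of support size estimation, where the $n^{1-o(1)}$ lower bound of Raskhodnikova, Ron, Shpilka and Smith~\cite{RRSS09} was followed by the tight bound $\Theta(n/\log n)$ of Valiant and Valiant~\cite{VV11}. Our use of polynomial approximation and moment matching follows~\cite{WY19}, and bounds on Laguerre polynomials appear in related work of Orlitsky, Suresh and Wu~\cite{OSW16}. Theorem~\ref{thm:tight}(b) is an adaptation of these known lower bound ideas. The main contributions here are the two algorithms.

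We rely on the classical results of Heilmann and Lieb~\cite{HL72} and Godsil~\cite{God81} on the matching polynomial. Its roots were used to study matchings in bounded degree graphs by Ab\'ert, Csikv\'ari, Frenkel and Kun~\cite{ACFK16}. Sparsifying a graph by a greedy matching on a sample is the filtering idea of~\cite{LMSV11}, and random contraction of vertices is from~\cite{AKLY16,CCE16}. The container procedure is due to Kleitman and Winston~\cite{KW82} and was brought to property testing by Blais and Seth~\cite{BS23}. Our pigeonhole argument over rapidly growing thresholds is modeled on the strong regularity lemma~\cite{AFKS00}.

\section{Preliminaries}

\paragraph{Graphs.} The input $G=(V,E)$ is a simple graph, and the algorithm knows $V$ and $m$. Internally we work with loopless multigraphs $H$. A pair $e$ of vertices has multiplicity $w(e)\in\mathbb Z_{\ge0}$. We write $|H|=\sum_ew(e)$ and $d(v)=\sum_uw(uv)$. Matchings and vertex covers refer to the underlying simple graph. Logarithms are natural.

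\paragraph{Samples.} A \emph{rate-$q$ sample} of $H$ contains $\mathrm{Poisson}(qw(e))$ distinguishable \emph{copies} of each pair $e$, independently. Drawing $\mathrm{Poisson}(qm)$ iid edges gives a rate-$q$ sample of $G$. To make the number of draws bounded, we abort if it exceeds $100$ times its mean, which has probability at most $0.01$. A sample can be split at random into independent samples of smaller rates, and it can be restricted to a subgraph. By the formula for Poisson factorial moments, for any pairs $e_1,\dots,e_r$, not necessarily distinct,
\begin{equation}\label{eq:factorial}
\E\big[\#\{(c_1,\dots,c_r):\text{the $c_i$ are distinct and $c_i$ is a copy of $e_i$}\}\big]=q^r\prod_{i=1}^rw(e_i).
\end{equation}

\paragraph{Known results.} The \emph{matching polynomial} of $H$ is $Z_H(z)=\sum_Mz^{|M|}\prod_{e\in M}w(e)$, where $M$ ranges over all matchings.

\begin{fact}[\cite{HL72}]\label{fact:HL}
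There are reals $x_1,\dots,x_{\MM(H)}>0$ such that $Z_H(z)=\prod_i(1+x_iz)$.
\end{fact}

\begin{fact}[Tutte--Berge formula, see~\cite{LP86}]\label{fact:TB}
There is a vertex set $X$ such that $\MM(H)=|X|+\sum_K\lfloor|K|/2\rfloor$, where $K$ ranges over the vertex sets of the connected components of $H-X$.
\end{fact}

\begin{fact}[\cite{Wu00}]\label{fact:Wu}
Let $F$ be a function of a Poisson process of total intensity at most $\Lambda$. If adding one point always changes $F$ by at most $\beta$, then for all $t>0$,
\[
\Prob[|F-\E F|>t]\le2\exp\Big(-\frac t{2\beta}\log\Big(1+\frac t{\beta\Lambda}\Big)\Big).
\]
\end{fact}

\section{Our Algorithm and Technical Overview}\label{sec:alg}

We first describe a quantity that approximates $\MM(H)$ when all of $H$ is known, and then show how to estimate it from samples.

\subsection{Offline Estimate}

For $\lambda\ge1$, draw a matching $M$ of $H$ with probability proportional to $\lambda^{|M|}\prod_{e\in M}w(e)$. This is the monomer--dimer model. By Fact~\ref{fact:HL}, the expected size of $M$ is
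\begin{equation}\label{eq:phi}
\Phi_\lambda(H)=\frac{\lambda Z_H'(\lambda)}{Z_H(\lambda)}=\sum_{i=1}^{\MM(H)}\frac{\lambda x_i}{1+\lambda x_i}.
\end{equation}

\begin{lemma}\label{lem:md}
(a) $\Phi_\lambda(H)\le\MM(H)\le\VC(H)\le(2+1/\lambda)\Phi_\lambda(H)$.

(b) If $H$ has at most $n$ vertices, $|H|\le Dn$ and $\lambda>1$, then $\MM(H)-\Phi_\lambda(H)\le n\log(1+2D)/\log\lambda$.
\end{lemma}
\begin{proof}
(a) Only the last inequality needs proof. Let $w(e)\ge1$. Adding $e$ is a bijection from the matchings that leave both its endpoints free to the matchings that contain it, and it multiplies probabilities by at least $\lambda$. So $e$ is uncovered by $V(M)$ with probability at most $\Prob[e\in M]/\lambda$. Adding one endpoint of each uncovered pair to $V(M)$ gives a vertex cover of expected size at most $(2+1/\lambda)\E|M|$.

(b) By Jensen's inequality, $Z_H(1)/Z_H(\lambda)=\E\lambda^{-|M|}\ge\lambda^{-\Phi_\lambda(H)}$. Also $Z_H(\lambda)\ge\lambda^{\MM(H)}$, and $Z_H(1)\le\prod_v(1+d(v))\le(1+2D)^n$. Hence $\lambda^{\MM(H)-\Phi_\lambda(H)}\le(1+2D)^n$.
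\end{proof}

Let $\mathcal T_j$ be the set of rooted plane trees with $j$ edges, so $|\mathcal T_j|\le4^j$. A map $\varphi$ from the nodes of a rooted tree to $V(H)$ is \emph{admissible} if it is injective on every path that starts at the root. The next lemma is Godsil's formula~\cite{God81}; we include the short proof.

\begin{lemma}\label{lem:trees}
For $j\ge1$, the power sum $P_j(H)=\sum_ix_i^j$ satisfies
\[
2P_j(H)=\sum_{T\in\mathcal T_j}\ \sum_{\varphi\text{ admissible}}\ \prod_{ab\in E(T)}w(\varphi(a)\varphi(b)).
\]
\end{lemma}
\begin{proof}
Let $R_{H,v}=Z_{H-v}(-z)/Z_H(-z)$. The identity $Z_H=Z_{H-v}+z\sum_uw(uv)Z_{H-v-u}$ gives
$R_{H,v}=\sum_{\ell\ge0}\big(z\sum_uw(uv)R_{H-v,u}\big)^\ell$.
By induction, the coefficient of $z^j$ in $R_{H,v}$ is the sum in the lemma, restricted to maps that send the root to $v$. Next, $\sum_v(Z_H-Z_{H-v})=2zZ_H'$, since a matching $M$ covers $2|M|$ vertices. Substituting $-z$ and using Fact~\ref{fact:HL}, we get $\sum_v(R_{H,v}-1)=2\sum_ix_iz/(1-x_iz)$. Compare coefficients.
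\end{proof}

\subsection{IID Edge Sample Version}

Let $S$ be a sample. A \emph{$j$-tree in $S$} consists of a tree $T\in\mathcal T_j$, an admissible map $\varphi$, and an assignment of \emph{distinct} copies from $S$ to the edges of $T$, in which $ab$ receives a copy of $\varphi(a)\varphi(b)$. Let $Q_j(S)$ be the number of $j$-trees. By~\eqref{eq:factorial} and Lemma~\ref{lem:trees}, a rate-$q$ sample of $H$ satisfies
\begin{equation}\label{eq:unbiased}
\E\,Q_j(S)=2q^jP_j(H).
\end{equation}
It remains to replace the summand in~\eqref{eq:phi} by a polynomial. No polynomial is close to it on all of $[0,\infty)$, so we allow an error that grows exponentially. The following lemma is proved in Appendix~\ref{app:poly}.

\begin{lemma}\label{lem:poly}
Let $a\ge1$ and $\delta\in(0,1/2]$, and let $k\ge2a\log^2(2/\delta)$ be an integer. There is a polynomial $g(y)=\sum_{j=1}^kg_jy^j$ with $|g_j|\le\binom kj/j!$ such that
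\[
\Big|g(y)-\frac{ay}{1+ay}\Big|\le2\delta\,\ee^{y/2}\qquad\text{for all }y\ge0.
\]
\end{lemma}

\begin{algorithm}[H]
\caption{Estimator for a multigraph $H$, with parameters $0<q\le1\le\lambda$ and $\delta\in(0,1/2]$.}\label{alg:roots}
\begin{algorithmic}[1]
\Procedure{Root-Estimate}{$H,q,\lambda,\delta$}
\State $k\gets\lceil16(\lambda/q)\log^2(2/\delta)\rceil$; let $g$ be given by Lemma~\ref{lem:poly} with $a=8\lambda/q$
\State Take independent rate-$q$ samples $S'$ and $S$ of $H$
\State Call a vertex \emph{surviving} if no copy in $S'$ is incident to it
\State Let $H^\circ$ and $S^\circ$ be the restrictions of $H$ and $S$ to the surviving vertices \Comment{$H^\circ$ is not observed}
\State \Return $F(S^\circ)$, where $F(\cdot)=\sum_{j=1}^kg_j\,Q_j(\cdot)/(2\cdot8^j)$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[H]
\caption{A $(2+\eps)$-approximation for graphs with $\MM(G)\ge N$.}\label{alg:main}
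\begin{algorithmic}[1]
\Procedure{Greedy-Then-Roots}{$G,N,\eps$}
\State $\delta\gets\eps/10^4$; \ $p\gets200\log^2(2/\delta)/(\delta^2\log N)$
\State Draw $\lceil pm\rceil$ iid edges, and build a matching $M$ from them greedily in order of arrival
\State $F\gets\textsc{Root-Estimate}(G-V(M),\ \delta p,\ 1/\delta,\ \delta)$
\State \Return $(|M|+F)/(1+200\delta)$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\paragraph{The role of the deletion step.}
A vertex of degree $d$ survives with probability $\ee^{-qd}$. So degrees in $H^\circ$ are typically $O(1/q)$, but some can be larger by a logarithmic factor, and the algorithm cannot tell which. Approximating uniformly up to the largest degree would lose the tight bound. We instead show that $\sum_i\ee^{qx_i/16}$ has small expectation for the roots of $H^\circ$, which is the quantity that the error term in Lemma~\ref{lem:poly} asks for. The greedy phase ensures that $q|H|$, and hence the number of deleted vertices, is small compared to $\MM(G)$.

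\section{Correctness of Algorithm~\ref{alg:main} (proof of Theorem~\ref{thm:tight}(a))}\label{sec:correct}

In the first two subsections we fix $H$ and the parameters of Algorithm~\ref{alg:roots}. We write $\eta=q|H|$ for the expected number of copies in each of $S$ and $S'$.

\subsection{Counting Patterns After Deletion}

A \emph{pattern} is a connected loopless multigraph $\Gamma$ with at least one edge. Let
\[
\hom(\Gamma)=\sum_\varphi\prod_{ab\in E(\Gamma)}w(\varphi(a)\varphi(b)),
\]
where $\varphi$ ranges over all maps $V(\Gamma)\to V(H)$ that send every node of degree at least $2$ to a surviving vertex. This is a function of $S'$.

\begin{lemma}\label{lem:pattern}
If $\Gamma$ has $r$ edges, then $q^r\,\E\hom(\Gamma)\le2^r(r-1)!\,\eta$.
\end{lemma}
\begin{proof}
Order the edges $f_1,\dots,f_r$ so that each $f_i$ with $i\ge2$ has an endpoint $a_i$ on an earlier edge. Each $a_i$ has degree at least $2$. Fix any map $\varphi$ of nonzero weight, and let $c_v=|\{i\ge2:\varphi(a_i)=v\}|$. A pair is incident to at most two vertices, so the vertices with $c_v>0$ all survive with probability at most $\prod_{v:c_v>0}\ee^{-qd(v)/2}$. We have $d^c\ee^{-qd/2}\le c!\,(2/q)^c$ and $\prod_vc_v!\le(r-1)!$. Hence the expected contribution of $\varphi$ is at most
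\[
(r-1)!\,(2/q)^{r-1}\;w(\varphi(f_1))\prod_{i=2}^r\frac{w(\varphi(f_i))}{d(\varphi(a_i))}.
\]
Sum over $\varphi$, eliminating $f_r,\dots,f_2$ in this order. If $f_i$ introduces a new node, its factor sums to $1$ over the image of that node. Otherwise its factor is at most $1$. The remaining factor $w(\varphi(f_1))$ sums to $2|H|$.
\end{proof}

\subsection{Bias and Variance}

\begin{lemma}\label{lem:biasvar}
The output $F$ of Algorithm~\ref{alg:roots} satisfies
\begin{enumerate}
\item[(a)] $\E\big|\E[F\mid S']-\Phi_\lambda(H^\circ)\big|\le2\delta(\MM(H)+\eta)$;
\item[(b)] $\E\big|F-\E[F\mid S']\big|\le5^k\sqrt\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $x_i$ be the numbers of Fact~\ref{fact:HL} for $H^\circ$, and let $y_i=qx_i/8$, so that $ay_i=\lambda x_i$. There are at most $\MM(H)$ of them. Given $S'$, the graph $S^\circ$ is a rate-$q$ sample of $H^\circ$. By~\eqref{eq:unbiased}, $\E[F\mid S']=\sum_ig(y_i)$. By~\eqref{eq:phi} and Lemma~\ref{lem:poly}, this differs from $\Phi_\lambda(H^\circ)$ by at most $2\delta\sum_i\ee^{y_i/2}$. Lemmas~\ref{lem:trees} and~\ref{lem:pattern} give
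\[
\E\sum_iy_i^j\le\frac1{2\cdot8^j}\cdot4^j\cdot2^j(j-1)!\,\eta=\frac{(j-1)!\,\eta}2.
\]
Therefore $\E\sum_i(\ee^{y_i/2}-1)\le\frac\eta2\sum_{j\ge1}2^{-j}/j\le\eta$.

(b) Write $Q_j=Q_j(S^\circ)$. Then $Q_j^2$ counts ordered pairs of $j$-trees. By~\eqref{eq:factorial}, the pairs with no common copy contribute exactly $\E[Q_j\mid S']^2$ to $\E[Q_j^2\mid S']$. So $\mathrm{Var}(Q_j\mid S')$ is the conditional expected number of pairs that share a copy.

Classify the pairs that share exactly $\ell\ge1$ copies by their two plane trees, by which $\ell$ edges of the first are identified with which $\ell$ edges of the second, and by the orientations of these identifications. There are at most $16^j\binom j\ell^2\ell!\,2^\ell$ classes. Gluing the two trees as a class prescribes gives a connected multigraph $\Gamma$ with $2j-\ell$ edges. If $\Gamma$ has a loop, the class is empty. Otherwise, by~\eqref{eq:factorial}, its conditional expected size is at most $q^{2j-\ell}\hom(\Gamma)$. Using Lemma~\ref{lem:pattern} and $\ell!\,(2j-\ell)!\le(2j)!\le4^j(j!)^2$,
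\[
\E\,\mathrm{Var}(Q_j\mid S')\le\sum_{\ell=1}^j16^j\binom j\ell^2\ell!\,2^\ell\cdot2^{2j-\ell}(2j-\ell)!\,\eta\le1024^j(j!)^2\eta.
\]
Thus $\E|Q_j-\E[Q_j\mid S']|\le32^jj!\sqrt\eta$. Since $|g_j|\le\binom kj/j!$, the quantity in (b) is at most $\sqrt\eta\sum_j\binom kj4^j\le5^k\sqrt\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tight}(a)}

Let $\mu=\MM(G)\ge N$, and take $N$ large enough that $p\le1$. The algorithm draws $O(pm)$ samples, as claimed.

Let $H_i$ be the graph induced by the unmatched vertices after $i$ greedy steps, and let $H=G-V(M)$ be the last of these. Step $i$ adds an edge to $M$ with probability $|H_{i-1}|/m$, and $|H_{i-1}|\ge|H|$. Hence $\mu\ge\E|M|\ge p\,\E|H|$. With $q=\delta p$, this gives $\E|S'|=\E\eta\le\delta\mu$.

Put $A=|M|+\Phi_{1/\delta}(H^\circ)$. A matching of $H^\circ$ extends $M$, so $A\le\mu$. The vertices of $M$, the deleted vertices and a vertex cover of $H^\circ$ together cover $G$. By Lemma~\ref{lem:md}(a),
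\[
\VC(G)\le(2+\delta)A+2|S'|.
\]

Our parameters give $k=\lceil0.08\log N\rceil$, so $5^k\le\delta\sqrt N\le\delta\sqrt\mu$ for large $N$. Averaging Lemma~\ref{lem:biasvar} over the greedy phase, we get
\[
\E\big||M|+F-A\big|\le2\delta(1+\delta)\mu+5^k\sqrt\mu\le4\delta\mu.
\]
By Markov's inequality, with probability at least $0.95$ the algorithm does not abort, $\big||M|+F-A\big|\le200\delta\mu$, and $|S'|\le50\delta\mu$. In that case the output $\hat\mu$ is at most $\mu$, and
\[
\VC(G)\le(2+\delta)(1+200\delta)\hat\mu+700\delta\,\VC(G).
\]
As $\delta=\eps/10^4$, this implies $\VC(G)\le(2+\eps)\hat\mu$. \qed

\section{A $(1\pm\eps)$-Approximation from $o(m)$ Samples}\label{sec:eps}

\subsection{Overview}

The main step is the following additive guarantee for multigraphs.

\begin{theorem}\label{thm:additive}
Let $\delta\in(0,1/2]$ and $h=\lceil1/\delta\rceil$. For sufficiently large $N$, let $p=1/\lfloor\log^{(2h+1)}N\rfloor$. Given a rate-$2p$ sample of any multigraph $G$ on $n\ge N$ vertices, one can estimate $\MM(G)$ within $\pm12\delta n$ with probability at least $0.99$.
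\end{theorem}

Section~\ref{sec:sparse} handles multigraphs of average degree $O(D)$, with failure probability about $\exp(-n/B)$ for some $B$ that depends only on $D$ and $\delta$. Section~\ref{sec:frames} defines a family of upper bounds on $\MM(G)$, each given by the matching number of an auxiliary graph, and shows that some of them are nearly tight. Section~\ref{sec:containers} lists enough of these bounds to include a nearly tight one.

The usual container bound would list $\exp(n\log D/D)$ auxiliary graphs of degree $O(D)$. That is too many, because $B$ is much larger than $D$. We therefore use a sequence $D_0\ll D_1\ll\cdots\ll D_h$, and list $\exp(O(n\log D_{i+1}/D_{i+1}))$ graphs whose degree is controlled by $D_i$. Section~\ref{sec:full} puts the pieces together.

\subsection{A Reliable Estimator for Sparse Multigraphs}\label{sec:sparse}

\begin{lemma}\label{lem:sparse}
For all $D\ge1$ and $\delta\in(0,1/2]$ there is an integer $B=B(D,\delta)$ with $D\le B\le\exp\big((3D)^{O(1/\delta)}\big)$, and an estimator $F^*$, with the following property. If $H$ has at most $n$ vertices and $|H|\le Dn$, then, given a rate-$(2\delta/D)$ sample of $H$,
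\[
\Prob\big[|F^*-\MM(H)|>7\delta n\big]\le2\exp(-n/B).
\]
\end{lemma}
\begin{proof}
Run Algorithm~\ref{alg:roots} with $q=\delta/D$ and $\lambda=(1+2D)^{1/\delta}$. Then $\eta\le\delta n$ and $D\le k\le(3D)^{O(1/\delta)}$. Let $\theta=8^k$. Obtain $S^*$ from $S^\circ$ by also deleting every vertex whose degree in $S$ exceeds $\theta$. The estimator is $F^*=F(S^*)$.

\paragraph{Bias.} A $j$-tree in $S^\circ$ that is not in $S^*$ uses a vertex incident to at least $\theta-k\ge\theta/2$ copies in $S$ that the tree does not use. So $Q_j(S^\circ)-Q_j(S^*)$ is at most $2/\theta$ times the number of ways to choose a $j$-tree in $S^\circ$, one of its $j+1$ nodes, and an unused copy in $S$ at the image of that node. Each such choice realizes a pattern with $j+1$ edges, in which only the new leaf may be mapped to a vertex that does not survive. By~\eqref{eq:factorial} and Lemma~\ref{lem:pattern},
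\[
\E[Q_j(S^\circ)-Q_j(S^*)]\le\frac2\theta\cdot4^j(j+1)\cdot2^{j+1}j!\,\eta.
\]
Hence $\E|F(S^\circ)-F^*|\le\frac{2\eta}\theta\sum_j(j+1)\binom kj\le\eta$. Next, $0\le\MM(H^\circ)-\Phi_\lambda(H^\circ)\le\delta n$ by Lemma~\ref{lem:md}(b), and $0\le\MM(H)-\MM(H^\circ)\le2|S'|$. Together with Lemma~\ref{lem:biasvar}(a), these bounds give
\[
|\E F^*-\MM(H)|\le\eta+2\delta(n/2+\eta)+\delta n+2\eta\le6\delta n.
\]

\paragraph{Concentration.} Add a copy of $uv$ to $S$ or to $S'$. The old and the new $S^*$ both have maximum degree at most $\theta$, and they coincide once $u$ and $v$ are removed. In each of them, a given vertex lies in at most $4^j(j+1)\theta^j$ of the $j$-trees. So $F^*$ changes by at most
\[
4\sum_{j=1}^k\frac{\binom kj}{2\cdot8^j}\,4^j(j+1)\theta^j\le2(1+\theta)^k\le2\cdot9^{k^2}=:\beta.
\]
The pair $(S,S')$ is a Poisson process of total intensity $2\eta\le n$. Fact~\ref{fact:Wu} gives $\Prob[|F^*-\E F^*|>\delta n]\le2\exp(-\delta^2n/(4\beta^2))$. Take $B=\lceil4\beta^2/\delta^2\rceil$.
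\end{proof}

\subsection{Upper Bounds from Frames}\label{sec:frames}

Fix a multigraph $G$ on a set $V$ of $n$ vertices.

\begin{definition}
A \emph{frame} is a pair of sets $U\subseteq W\subseteq V$. Let $E(U,W)$ be the set of pairs with both endpoints in $W$ and at least one in $U$. The multigraph $G_{U,W}$ has two disjoint copies of $W$ as its vertices. On each copy it has the edges of $G$ in $E(U,W)$. In addition, the two copies of every vertex of $W\setminus U$ are joined by one edge, called a \emph{rung}. The \emph{value} of the frame is
\[
\Psi(U,W)=|V\setminus W|+\tfrac12\MM(G_{U,W}).
\]
\end{definition}

Let $X$ be a set as in Fact~\ref{fact:TB}. Let $Z$ be the union of the components of $G-X$ that have at most $1/\delta$ vertices, and let $Y=V\setminus(X\cup Z)$.

\begin{lemma}\label{lem:frame}
Every frame satisfies
\[
\MM(G)\le\Psi(U,W)\le\MM(G)+\delta n/2+\big|(Z\setminus U)\cup(Y\setminus W)\big|.
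\]
\end{lemma}
\begin{proof}
Take a maximum matching of $G$, and discard its at most $|V\setminus W|$ edges that are not inside $W$. Replace each remaining edge in $E(U,W)$ by its two copies, and each edge inside $W\setminus U$ by the rungs at its two endpoints. This gives a matching of $G_{U,W}$ with at least $2(\MM(G)-|V\setminus W|)$ edges, which proves the first inequality.

For the second, let $X'=X\cup(Z\setminus U)\cup(Y\setminus W)$, and note that $V\setminus W\subseteq X'$. Delete both copies of $X'\cap W$ from $G_{U,W}$. The remaining vertices of $Z$ lie in $U$, so they have no rungs, and they have no neighbors in $Y$. Apart from these, at most $2|Y|$ vertices remain. Therefore $\MM(G_{U,W})\le2|X'\cap W|+2\MM(G[Z])+|Y|$, and
\[
\Psi(U,W)\le|X'|+|Y|/2+\MM(G[Z]).
\]
The set $Y$ consists of at most $\delta n$ components. So Fact~\ref{fact:TB} gives $\MM(G)\ge|X|+|Y|/2-\delta n/2+\MM(G[Z])$.
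\end{proof}

We next show that a frame that looks sparse in a sample is sparse. Let $S_0$ be the set of pairs that appear in a rate-$p$ sample of $G$, where $p\le1$. Define $\widetilde G$ by resetting the multiplicity of every pair in $S_0$ to $1$, and denote its multiplicities by $\widetilde w$. It has the same underlying simple graph as $G$. A fresh sample of $G$ gives a sample of $\widetilde G$ at the same rate, because we can generate the copies of the pairs in $S_0$ ourselves.

\begin{lemma}\label{lem:transfer}
With probability at least $1-(3/\ee^2)^n$, every frame satisfies
\[
\sum_{e\in E(U,W)}\widetilde w(e)\le\frac4p\big(n+|S_0\cap E(U,W)|\big).
\]
\end{lemma}
\begin{proof}
For a pair $e$, let $\xi_e=1/2$ if $e\in S_0$, and $\xi_e=\ee^{pw(e)/2}$ otherwise. With $u=\ee^{-pw(e)/2}$ we have $\E\xi_e=(1-u^2)/2+u\le1$. The $\xi_e$ are independent, and there are $3^n$ frames. By Markov's inequality, with the stated probability $\prod_{e\in E(U,W)}\xi_e\le\ee^{2n}$ for all frames. Taking logarithms, the pairs of $E(U,W)$ outside $S_0$ have total multiplicity at most $\frac2p(2n+|S_0\cap E(U,W)|)$. The other pairs have multiplicity $1$ in $\widetilde G$.
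\end{proof}

\subsection{Containers at Separated Scales}\label{sec:containers}

\begin{lemma}\label{lem:containers}
Let $J$ be a simple graph on $r$ vertices, and let $1\le D_0\le\dots\le D_h$ be integers. One can construct families $\mathcal C_0,\dots,\mathcal C_{h-1}$ of vertex sets such that:
\begin{enumerate}
\item[(a)] $|\mathcal C_i|\le(\ee D_{i+1})^{r/D_{i+1}}$, and every set in $\mathcal C_i$ induces a subgraph of maximum degree at most $D_i$;
\item[(b)] for every integer $b\ge1$ and every set $I$ that induces a subgraph of maximum degree less than $b$, there is $C\in\bigcup_i\mathcal C_i$ with $|I\setminus C|\le r/h+br/D_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For any vertex set $I$, consider the following process. Start with $R=V(J)$. Repeatedly pick a vertex $v$ of maximum degree in $J[R]$, breaking ties by a fixed order. If $v\in I$, remove $v$ and its neighbors from $R$. Otherwise remove only $v$. Let $R_i(I)$ be the set $R$ at the first moment when all degrees in $J[R]$ are at most $D_i$. Then $R_0(I)\subseteq\dots\subseteq R_h(I)$.

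Until $R_i(I)$ is reached, each picked vertex of $I$ removes more than $D_i$ vertices. So at most $r/D_i$ vertices of $I$ are picked, and the set of these vertices determines $R_i(I)$. Hence $R_i(I)$ takes at most $\sum_{j\le r/D_i}\binom rj\le(\ee D_i)^{r/D_i}$ values as $I$ varies. For each possible value $R$ of $R_{i+1}(\cdot)$, put into $\mathcal C_i$ one largest subset of $R$ that induces maximum degree at most $D_i$. This gives (a).

For (b), choose $i<h$ with $|R_{i+1}(I)\setminus R_i(I)|\le r/h$. Let $C\in\mathcal C_i$ be the subset chosen for $R_{i+1}(I)$. Since $R_i(I)$ was a candidate, $|R_{i+1}(I)\setminus C|\le r/h$. A vertex of $I$ leaves $R$ only in a step that picks a vertex of $I$, and such a step removes at most $b$ vertices of $I$. So $|I\setminus R_{i+1}(I)|\le br/D_0$.
\end{proof}

\subsection{The Full Algorithm}\label{sec:full}

Set $D_0=1/p$, and for $i\ge0$ let $B_i=B(9D_i^2,\delta)$ and $D_{i+1}=16B_i^2$, with $B$ as in Lemma~\ref{lem:sparse}. For large $N$ we have $D_0\ge\delta^{-2}$ and $D_i\le D_{i+1}\le\exp(\exp(D_i))$. In particular $D_h\le\log N$.

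\begin{algorithm}[H]
\caption{Additive estimate of $\MM(G)$ from two independent rate-$p$ samples.}\label{alg:frames}
\begin{algorithmic}[1]
\Procedure{Minimize-Over-Frames}{$G,\delta,p$}
\State Let $S_0$ be the set of pairs in the first sample
\State Let $J$ be the bipartite graph on $V\times\{1,2\}$ in which $(u,1)\sim(v,2)$ iff $uv\in S_0$
\State Construct $\mathcal C_0,\dots,\mathcal C_{h-1}$ for $J$ by Lemma~\ref{lem:containers}
\For{each $i<h$ and each $C\in\mathcal C_i$}
\State $W\gets\{v:(v,2)\in C\}$; \ $U\gets\{v\in W:(v,1)\in C\}$
\State Using the second sample, compute $F^*$ of Lemma~\ref{lem:sparse} for $\widetilde G_{U,W}$, with $D=9D_i^2$
\State Record $|V\setminus W|+F^*/2$
\EndFor
\State \Return the smallest recorded value
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
We analyze Algorithm~\ref{alg:frames}. Condition on a first sample for which the conclusion of Lemma~\ref{lem:transfer} holds. This fixes $\widetilde G$ and the list of frames. Values of frames are the same in $G$ and $\widetilde G$.

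\paragraph{All recorded values are accurate.} Consider the frame obtained from a set $C\in\mathcal C_i$. Each vertex of $U$ has at most $D_i$ neighbors in $W$ along pairs of $S_0$. So $|S_0\cap E(U,W)|\le D_in$, and
\[
|\widetilde G_{U,W}|\le8D_0(1+D_i)n+n\le9D_i^2\cdot2n.
\]
This multigraph has at most $2n$ vertices. We can sample from it at any rate up to $p/2$: split the second sample in two, use one half for each copy of $W$, and generate the copies of the rungs ourselves. The rate $2\delta/(9D_i^2)$ needed by Lemma~\ref{lem:sparse} is below $p/2$. Hence the recorded value is within $7\delta n$ of $\Psi(U,W)$, except with probability $2\exp(-2n/B_i)$.

Since $D_{i+1}=16B_i^2$, we have $|\mathcal C_i|\le(\ee D_{i+1})^{2n/D_{i+1}}\le\exp(n/B_i)$. By a union bound, all recorded values are accurate except with probability $2h\exp(-n/\log N)$. For large $N$, this and the failure probability of Lemma~\ref{lem:transfer} add up to less than $0.01$.

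\paragraph{Some listed frame is nearly tight.} With $Y$ and $Z$ as in Section~\ref{sec:frames}, let
\[
I=(Z\times\{1\})\cup((Y\cup Z)\times\{2\}).
\]
Every edge of $J[I]$ comes from an edge inside a component of $G-X$ with at most $b=\lfloor1/\delta\rfloor$ vertices. So $J[I]$ has maximum degree less than $b$. Lemma~\ref{lem:containers}(b) gives a listed set $C$ with $|I\setminus C|\le2n/h+2bn/D_0\le4\delta n$. For its frame, each vertex of $(Z\setminus U)\cup(Y\setminus W)$ has a copy in $I\setminus C$. By Lemma~\ref{lem:frame}, this frame has value at most $\MM(G)+4.5\delta n$, and every frame has value at least $\MM(G)$. So the output is within $12\delta n$ of $\MM(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eps}]
Let $\mu=\MM(G)$ and $\gamma=\eps/1000$. By Theorem~\ref{thm:tight}(a), $O(m/\log N)$ samples give a number $A$ with $A\le\mu\le3A$, with probability at least $0.95$. Assume that this holds, and set $n'=\lceil3A/\gamma\rceil$. Then $N\le\mu/\gamma\le n'\le4\mu/\gamma$.

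Map the vertices of $G$ independently and uniformly to $n'$ buckets. Let $G'$ be the resulting multigraph, with loops removed. A sample of $G$ maps to a sample of $G'$ at the same rate. A matching of $G'$ lifts to a matching of $G$, so $\MM(G')\le\mu$. Conversely, fix a maximum matching of $G$. For each of its edges, the probability that an endpoint shares a bucket with another matched vertex is at most $4\mu/n'\le4\gamma$. The other edges form a matching in $G'$. Hence $\MM(G')\ge(1-400\gamma)\mu$ with probability at least $0.99$.

Apply Theorem~\ref{thm:additive} to $G'$ with $\delta=\gamma^2$. This uses $O(m/\log^{(h)}N)$ samples for some $h=O(1/\eps^2)$, and its error is at most $12\gamma^2n'\le48\gamma\mu$. The total error is less than $\eps\mu$. Including the chance of aborting, the failure probability is at most $0.08$.
\end{proof}

\section{Lower Bound on the Number of Samples}\label{sec:lower}

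We prove Theorem~\ref{thm:tight}(b). The construction needs two distributions with matching moments, one concentrated at zero and one supported away from zero. The following lemma is a variant of the dual polynomial for OR~\cite{Spa08}. Its proof is in Appendix~\ref{app:moments}.

\begin{lemma}\label{lem:moments}
For integers $b\ge2$ and $L\ge1$ there are random variables $\Lambda^{\rm NO}\in[0,bL^2]$ and $\Lambda^{\rm YES}\in[1,bL^2]$ with the same first $L$ moments, such that $\Prob[\Lambda^{\rm NO}\ne0]\le7/b$.
\end{lemma}

\paragraph{Defining the distributions.}
Let $b=\lceil100C\rceil$, $L=\lceil2\log N\rceil$, $r=bL^2$ and $t=bN$. For large $N$ we have $r\le t$ and $tr+N\le m$. The graph has three parts on disjoint vertex sets:
\begin{enumerate}
\item $N$ isolated edges;
\item a subgraph of a fixed complete bipartite graph $K_{N,\lceil m/N\rceil}$;
\item a bipartite graph on the vertices $u_i$ and $v_i$, $i\in\mathbb Z_t$.
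\end{enumerate}
There are $tr$ \emph{slots} $(i,j)\in\mathbb Z_t\times\{1,\dots,r\}$, and the slots with the same $i$ form a \emph{group}. To each slot we assign its own edge $f_{i,j}$ of $K_{N,\lceil m/N\rceil}$. We also fix $m-tr-N$ other edges of this complete bipartite graph, which are always present.

For each $i$, draw $\Lambda_i$ independently from the distribution of $\Lambda^{\rm NO}$ or of $\Lambda^{\rm YES}$, according to the case. Given $\Lambda_i$, each slot $(i,j)$ is independently \emph{on} with probability $\Lambda_i/r$. The slot contributes the edge $u_iv_{i+j}$ if it is on, and the edge $f_{i,j}$ otherwise. In both cases the graph is simple and bipartite. It has exactly $m$ edges, $O(bN+m/N)$ vertices, and a matching of size $N$.

\paragraph{The gap in matching size.}
In the NO case, $\MM(G)\le2N+|\{i:\Lambda_i\ne0\}|$. The last term is binomial with mean at most $7N$. So $\MM(G)\le10N$ with probability $1-o(1)$ as $N\to\infty$.

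In the YES case every $\Lambda_i\ge1$. So the third part contains a random graph in which each slot is on independently with probability $1/r$. Each $u_i$ and each $v_i$ belongs to $r$ slots. The expected number of isolated edges in this random graph is therefore $t(1-1/r)^{2(r-1)}\ge t/\ee^2$. Changing one group changes its matching number by at most $1$. By the bounded differences inequality, $\MM(G)\ge t/8>10CN$ with probability $1-o(1)$.

Thus an algorithm as in Theorem~\ref{thm:tight}(b) would identify each of the two cases with probability $2/3-o(1)$.

\paragraph{Indistinguishability.}
Index the $m$ edges by the slots and the fixed edges. We generate $s$ samples by drawing $s$ uniform indices, independently of the graph, and revealing the corresponding edges. Suppose that $s\le m/(\ee^2bL)$. The probability that some group is drawn more than $L$ times is at most
\[
t\binom sL\Big(\frac rm\Big)^L\le t\Big(\frac{\ee bLs}m\Big)^L\le t\ee^{-L}=o(1).
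\]
Now fix a sequence of indices for which this does not happen. Within a group, the probability that $\alpha$ given slots are on and $\alpha'$ given slots are off is $\E[(\Lambda_i/r)^\alpha(1-\Lambda_i/r)^{\alpha'}]$. For $\alpha+\alpha'\le L$ this is the same in both cases, by Lemma~\ref{lem:moments}. Groups are independent, so the samples have the same conditional distribution in both cases. The total variation distance between the two sample distributions is therefore $o(1)$. This contradicts the previous paragraph when $c$ is small enough in terms of $C$. \qed

\begin{thebibliography}{KMNT20}\small
\bibitem[ACFK16]{ACFK16} M.~Ab\'ert, P.~Csikv\'ari, P.~Frenkel and G.~Kun. Matchings in Benjamini--Schramm convergent graph sequences. \emph{Trans. Amer. Math. Soc.}, 2016.
\bibitem[AFKS00]{AFKS00} N.~Alon, E.~Fischer, M.~Krivelevich and M.~Szegedy. Efficient testing of large graphs. \emph{Combinatorica}, 2000.
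\bibitem[AKLY16]{AKLY16} S.~Assadi, S.~Khanna, Y.~Li and G.~Yaroslavtsev. Maximum matchings in dynamic graph streams and the simultaneous communication model. \emph{SODA}, 2016.
\bibitem[BS23]{BS23} E.~Blais and C.~Seth. Testing graph properties with the container method. \emph{FOCS}, 2023.
\bibitem[CCE+16]{CCE16} R.~Chitnis, G.~Cormode, H.~Esfandiari, M.~Hajiaghayi, A.~McGregor, M.~Monemizadeh and S.~Vorotnikova. Kernelization via sampling with applications to finding matchings and related problems in dynamic graph streams. \emph{SODA}, 2016.
\bibitem[FHM26a]{FHM26a} A.~Farhadi, M.~Hajiaghayi and M.~Monemizadeh. Constant-factor matching-size estimation in random-order streams. arXiv:2611.21294, 2026.
\bibitem[FHM26b]{FHM26b} A.~Farhadi, M.~Hajiaghayi and M.~Mahdavi. Maximum-weight matching in random-order streams: a one-pass $(1-\eps)$-approximation. arXiv:2611.17248, 2026.
\bibitem[God81]{God81} C.~Godsil. Matchings and walks in graphs. \emph{J. Graph Theory}, 1981.
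\bibitem[HL72]{HL72} O.~Heilmann and E.~Lieb. Theory of monomer-dimer systems. \emph{Comm. Math. Phys.}, 1972.
\bibitem[KKS14]{KKS14} M.~Kapralov, S.~Khanna and M.~Sudan. Approximating matching size from random streams. \emph{SODA}, 2014.
\bibitem[KMNT20]{KMNT20} M.~Kapralov, S.~Mitrovi\'c, A.~Norouzi-Fard and J.~Tardos. Space efficient approximation to maximum matching size from uniform edge samples. \emph{SODA}, 2020. arXiv:1907.05725.
\bibitem[KW82]{KW82} D.~Kleitman and K.~Winston. On the number of graphs without 4-cycles. \emph{Discrete Math.}, 1982.
\bibitem[LMSV11]{LMSV11} S.~Lattanzi, B.~Moseley, S.~Suri and S.~Vassilvitskii. Filtering: a method for solving graph problems in MapReduce. \emph{SPAA}, 2011.
\bibitem[LP86]{LP86} L.~Lov\'asz and M.~Plummer. \emph{Matching Theory}. North-Holland, 1986.
\bibitem[MMPS17]{MMPS17} M.~Monemizadeh, S.~Muthukrishnan, P.~Peng and C.~Sohler. Testable bounded degree graph properties are random order streamable. \emph{ICALP}, 2017.
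\bibitem[NO08]{NO08} H.~Nguyen and K.~Onak. Constant-time approximation algorithms via local improvements. \emph{FOCS}, 2008.
\bibitem[OSW16]{OSW16} A.~Orlitsky, A.~T.~Suresh and Y.~Wu. Optimal prediction of the number of unseen species. \emph{PNAS}, 2016.
\bibitem[RRSS09]{RRSS09} S.~Raskhodnikova, D.~Ron, A.~Shpilka and A.~Smith. Strong lower bounds for approximating distribution support size and the distinct elements problem. \emph{SIAM J. Comput.}, 2009.
\bibitem[\v{S}pa08]{Spa08} R.~\v{S}palek. A dual polynomial for OR. arXiv:0803.4516, 2008.
\bibitem[Sze75]{Sze75} G.~Szeg\H{o}. \emph{Orthogonal Polynomials}, 4th edition. AMS, 1975.
\bibitem[VV11]{VV11} G.~Valiant and P.~Valiant. Estimating the unseen: an $n/\log(n)$-sample estimator for entropy and support size, shown optimal via new CLTs. \emph{STOC}, 2011.
\bibitem[Wu00]{Wu00} L.~Wu. A new modified logarithmic Sobolev inequality for Poisson point processes and several applications. \emph{Probab. Theory Related Fields}, 2000.
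\bibitem[WY19]{WY19} Y.~Wu and P.~Yang. Chebyshev polynomials, moment matching, and optimal estimation of the unseen. \emph{Ann. Statist.}, 2019.
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:poly}}\label{app:poly}

The Laguerre polynomials $L_\ell(y)=\sum_{j=0}^\ell\binom\ell j(-y)^j/j!$ satisfy the following two classical facts~\cite{Sze75}, for $y\ge0$ and $0\le t<1$:
\[
|L_\ell(y)|\le\ee^{y/2},\qquad(1-t)\sum_{\ell\ge0}t^\ell L_\ell(y)=\exp\Big(-\frac{yt}{1-t}\Big).
\]
Put $t(s)=as/(1+as)$ and $\pi_\ell=\int_0^\infty\ee^{-s}(1-t(s))\,t(s)^\ell\,ds$. The numbers $\pi_\ell$ form a probability distribution, and
\[
\frac1{1+ay}=\int_0^\infty\ee^{-s}\ee^{-asy}\,ds=\sum_{\ell\ge0}\pi_\ell L_\ell(y).
\]
Hence $ay/(1+ay)=\sum_\ell\pi_\ell(1-L_\ell(y))$. Define $g(y)=\sum_{\ell\le k}\pi_\ell(1-L_\ell(y))$. It has no constant term, and $|g_j|\le\sum_{\ell\le k}\pi_\ell\binom\ell j/j!\le\binom kj/j!$.

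Let $s_0=\log(2/\delta)\ge1$. For $s\le s_0$ we have $t(s)\le1-1/(2as_0)$. Since $k\ge2as_0^2$,
\[
\sum_{\ell>k}\pi_\ell=\int_0^\infty\ee^{-s}t(s)^{k+1}\,ds\le\ee^{-s_0}+\ee^{-k/(2as_0)}\le\delta.
\]
The error of $g$ at $y$ is therefore at most $\delta(1+\ee^{y/2})\le2\delta\,\ee^{y/2}$. \qed

\section{Proof of Lemma~\ref{lem:moments}}\label{app:moments}

Consider the $L+2$ points $0,1,b,4b,\dots,bL^2$. For each such point $x$, let $\omega(x)=\prod_{x'\ne x}(x-x')^{-1}$, the product being over the other points. By Lagrange interpolation, $\sum_x\omega(x)f(x)=0$ for every polynomial $f$ of degree at most $L$. The signs of $\omega$ alternate along the points, so $\omega(0)$ and $\omega(1)$ have opposite signs.

Let $\Lambda^{\rm NO}$ be distributed proportionally to $|\omega|$ on the points where $\omega$ has the sign of $\omega(0)$. Let $\Lambda^{\rm YES}$ be distributed proportionally to $|\omega|$ on the other points, all of which are at least $1$. Taking $f=1$ shows that the two normalizing constants are equal. Hence the first $L$ moments agree. Finally, for $1\le i\le L$,
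\[
\frac{|\omega(bi^2)|}{|\omega(0)|}=\frac1{bi^2-1}\prod_{\substack{1\le j\le L\\ j\ne i}}\frac{j^2}{|i^2-j^2|}=\frac1{bi^2-1}\cdot\frac{2(L!)^2}{(L-i)!\,(L+i)!}\le\frac4{bi^2}.
\]
Since $\Lambda^{\rm NO}$ never equals $1$, we get $\Prob[\Lambda^{\rm NO}\ne0]\le\sum_{i\ge1}4/(bi^2)\le7/b$. \qed

\end{document}
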